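\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title{Strong recurrence of the frog model on the $d$-ary tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the frog model on the rooted $d$-ary tree with i.i.d.\ numbers of sleeping frogs. We prove that recurrence always implies strong recurrence: the root is visited at a linear rate, and the visited set contains a linearly growing ball. This answers a question of Hoffman, Johnson and Junge and rules out the weakly recurrent phase suggested by their simulations. For Poisson initial conditions, we show that the critical model is transient and that the critical density is asymptotic to $d/e$. Finally, every recurrent model covers the tree of height $n$ in time $O(n\log n)$. This includes the binary tree with one frog per site.
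\end{abstract}

\maketitle

\section{Introduction}

Let $\T$ be the tree with root $o$ in which every vertex has $d\ge2$ children, and let $\pi$ be a probability measure on $\{0,1,2,\dots\}$. The \emph{frog model} starts with one awake frog at $o$ and $\eta_v$ sleeping frogs at each $v\ne o$, where the $\eta_v$ are independent with law $\pi$. Awake frogs perform independent discrete-time simple random walks and wake the frogs at the vertices they visit. We write $T_v$ for the time of the first visit to $v$, $N_t$ for the number of frogs at $o$ at time $t$, and $V_t=N_1+\dots+N_t$.

The model is \emph{recurrent} if $V_\infty=\infty$ almost surely. Otherwise $V_\infty<\infty$ almost surely, by the zero-one law of \cite{HJJ17,KZ17}, and the model is \emph{transient}. With one frog per site, it is recurrent for $d=2$ and transient for $d\ge5$ \cite{HJJ17}. For $\pi=\Poi(\mu)$, there is a critical density $\mu_c(d)\in(0,\infty)$ with transience for $\mu<\mu_c(d)$ and recurrence for $\mu>\mu_c(d)$ \cite{HJJ16}.

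\smallskip

The root can be occupied only at even times. A recurrent model is called \emph{strongly recurrent} if $\inf_t\P(N_{2t}\ge1)>0$, and \emph{weakly recurrent} otherwise. On the basis of simulations, Hoffman, Johnson and Junge \cite{HJJ17} asked whether the model with one frog per site is strongly recurrent for $d=2$ and weakly recurrent for $d=3$. They later proved that $V_t$ grows linearly for Poisson densities $\mu\ge Cd^2$ \cite{HJJ19a}. Since $\mu_c(d)$ has order $d$ \cite{JJ16}, this leaves a wide range in which a weakly recurrent phase could occur.

\subsection{Results}
Our main result shows that there is no such phase. It requires no moment assumption on $\pi$. Let $|v|$ be the distance from $v$ to $o$.

\begin{theorem}\label{thm:strong}
Let $d\ge2$ and let $\pi$ be arbitrary. If the frog model is recurrent, then there exist $c,C\in(0,\infty)$ such that for all integers $t\ge1$,
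\begin{align}
\P\big(T_v\le t\text{ for all }|v|\le ct\big)&\ge1-Ce^{-ct},\label{eq:ball}\\
\P(V_t\ge ct)&\ge 1-Ce^{-ct},\label{eq:visits}\\
\P(N_{2t}\ge1)&\ge c.\label{eq:occupied}
\end{align}
\end{theorem}

\begin{remark}
With one frog per site, the model is therefore strongly recurrent for $d=2$ and is not weakly recurrent for any $d$. We do not decide whether it is recurrent or transient for $d=3,4$.
\end{remark}

The proof yields a finite-size criterion for recurrence, which determines the behavior at the critical point.

\begin{theorem}\label{thm:critical}
For every $d\ge2$, the set of laws $\pi$ for which the model is recurrent is open in total variation. In particular, the Poisson frog model is transient at $\mu=\mu_c(d)$.
\end{theorem}

Johnson and Junge \cite{JJ16} proved that $0.24d\le\mu_c(d)\le2.28d$ for large $d$. We find the constant.

\begin{theorem}\label{thm:asymptotic}
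We have
\[
\lim_{d\to\infty}\frac{\mu_c(d)}{d}=\frac1e .
\]
Furthermore, $\E[V_\infty]<\infty$ for every law $\pi$ with mean at most $d/e-5/4$.
\end{theorem}

Finally, consider the frog model on the finite tree $B(n)=\{v:|v|\le n\}$. Its \emph{cover time} is the first time by which all vertices have been visited.

\begin{theorem}\label{thm:cover}
If the frog model on $\T$ is recurrent, then there exists $C<\infty$ such that the cover time of $B(n)$ is at most $Cn\log n$ with probability tending to $1$.
\end{theorem}

\begin{remark}
Benjamini asked whether the cover time with one frog per site is polynomial in $n$, see \cite{Her18,HJJ19b}. Theorem~\ref{thm:cover} gives a positive answer for $d=2$. For Poisson frogs, it extends the bound of \cite{HJJ19b} from $\mu\ge Cd^2$ to all $\mu>\mu_c(d)$, and the order $n\log n$ is optimal by \cite{Her18}. We do not treat the cover time of transient models.
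\end{remark}

\subsection{Proof ideas}
We take the viewpoint of a single ray from Makowiec and Sapozhnikov \cite{MS26}, who found the critical curve of loop percolation on the regular tree. They restrict the model to a single ray and observe that it renews at the edges which no loop traverses. The probability of such an edge is an explicit Poisson void probability, and a generating function converts it into exponential decay of the holding times.

Our proof has three loosely analogous steps. The time needed to travel along a ray is dominated by a renewal process (Lemma~\ref{l:renewal}). A holding time is long only if no frog makes a prescribed short journey, which is a void probability. It is no longer explicit, but it is controlled by the renewal process itself. Indeed, level $j$ has $d^j$ vertices, and a frog from that level returns with probability $d^{-j}$. Thus the number of returning frogs is comparable to the visited length of a typical ray (Lemma~\ref{l:arrivals}).

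The result is a nonlinear inequality for the generating function of the holding time. To make it self-improving, we let two independent subtrees compete in each renewal step, which squares the tail probability. Recurrence is needed only to start the argument.

The constant $1/e$ has a similar heuristic explanation. Let $\mu=\alpha d$ with $d$ large, and suppose that each edge below a visited vertex is traversed by $\Poi(x)$ frogs. The distance to the first untraversed edge of a ray then has mean $e^x$, and each unit of this distance contributes $\alpha$ to $x$. The equation $x=\alpha e^x$ has a solution exactly when $\alpha\le1/e$.

\subsection{Literature review}
Recurrence of the frog model on $\mathbb Z^d$ is due to Telcs and Wormald \cite{TW99}. The subadditivity of visiting times, which we use repeatedly, underlies the shape theorem of \cite{AMP02}.

The closest earlier works are \cite{HJJ19a,HJJ19b}. There, too, frogs returning from side branches drive the process along a path, and Section~\ref{sec:cover} follows the overall plan of \cite{HJJ19b}. Those papers compare the return times with a Poisson process, which is where $\mu\ge Cd^2$ enters. Section~\ref{sec:upper} uses the non-backtracking recursion and the Poisson bootstrap of \cite{HJJ16,JJ16}; the new step there is a sharp estimate for the number of children that are entered. The queue in Lemma~\ref{l:queue} is a version of the stack construction of Diaconis and Fulton \cite{DF91}.

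Renewal theory was applied to the survival of frogs with finite lifetimes by Gallo and Rodr\'iguez \cite{GR18}. For recent results on models with finite lifetimes, see \cite{AJ25,MK26}. The sharpness theorem of \cite{MS26} has been extended to general Poisson ensembles on trees in \cite{BDKM26}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains notation and tools. In Section~\ref{sec:decay}, we construct the renewal process and state the finite-size criterion. Its key ingredient, Proposition~\ref{p:holding}, is proven in Section~\ref{sec:generating}. Theorems~\ref{thm:strong} and~\ref{thm:critical} are proven in Section~\ref{sec:proofs}, Theorem~\ref{thm:asymptotic} in Section~\ref{sec:asymptotic}, and Theorem~\ref{thm:cover} in Section~\ref{sec:cover}.

\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Notation}
Let $\T_v$ consist of $v$ and its descendants. For $v\ne o$, let $\bar v$ be the parent of $v$ and let $v^*$ be a fixed sibling of $v$. We write $P_v$ for the law of the simple random walk $(S_t)$ started at $v$, and set
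\[
\nu=\frac{d-1}{d+1}\ge\frac13,\qquad p=\P(\eta_v\ge1).
\]
We assume $p>0$, since otherwise the model is transient. Unnumbered constants $c,C$ may change from line to line.

Each sleeping frog is assigned an independent random walk path in advance, which it follows from the moment it wakes. The frogs at each vertex are numbered.

A \emph{seed} at $v\ne o$ is a random walk from $v$ conditioned never to visit $\bar v$; the conditioning event has probability $1-1/d\ge\frac12$. The \emph{process in $\T_v$} starts at time $0$ with a seed at $v$. It uses only the sleeping frogs of $\T_v\setminus\{v\}$ and stops them at $\bar v$. We write $T^v_w$ for the time of its first visit to $w$, and $Y_v(t)$ for the number of frogs that have reached $\bar v$ by time $t$. Up to isomorphism, its law does not depend on $v$.

For $v=o$, the seed is the initial frog and the process in $\T_o$ is the frog model itself. We put $\bar o=o$ and let $Y_o(t)$ count the initially sleeping frogs that have reached $o$ by time $t$.

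Waking frogs earlier, or stopping them later, can only make visits happen earlier. This follows by induction along the chain of frogs leading to a visit. In particular, suppose that in the process in $\T_v$ a frog is at $u\ne v$ at time $t$ and then never leaves $\T_u$. Using its remaining path as the seed at $u$, we have
\begin{equation}\label{eq:subadditive}
T^v_w\le t+T^u_w,\qquad w\in\T_u.
\end{equation}
We call $u\ne o$ \emph{fertile} if $\eta_u\ge1$ and the first frog of $u$ never leaves $\T_u$. Vertices are fertile independently, with probability at least $p/2$.

\subsection{Random walk estimates}

\begin{lemma}\label{l:walk}
The following hold with constants that do not depend on $v$.
\begin{enumerate}
\item[(a)] If $w\in\T_v$ and $\dist(v,w)=j\ge1$, then the walk from $w$ hits $\bar v$ within $12j$ steps with probability at least $\frac12d^{-j-1}$.
\item[(b)] A seed at $v$ escapes along a ray $v=\xi_0,\xi_1,\dots$, and the time $H_j$ of its first visit to $\xi_j$ satisfies $\P(H_j>t)\le Cd^{j/2}e^{-ct}$.
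\item[(c)] For every $A$ there is $c>0$ such that $d^{|v|}P_v(S_r=o)\ge c/\sqrt r$ whenever $r$ is large enough, $r-|v|$ is even, and $\big||v|-\nu r\big|\le A\sqrt r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the walk on $\mathbb Z$ from $0$ with steps $+1$ and $-1$ of probabilities $\frac d{d+1}$ and $\frac1{d+1}$. Away from $o$, the increments of $|S|$ are those of $X$.

The walk $X$ hits $-k$ with probability $d^{-k}$. Conditioning on this event reverses the drift, so the conditional mean hitting time is $k/\nu\le3k$. Markov's inequality, with $k\le j+1\le 2j$, gives (a).

If $H_j>t$, then the seed is at distance less than $j$ from $v$ at some time $r>t-1$. Since $\E[d^{-X_r/2}]=(2\sqrt d/(d+1))^r$, a union bound over $r$ gives (b). The conditioning costs at most a factor $2$, and reflection at $o$ only increases the distance.

By reversibility and the ballot theorem,
\[
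d^{|v|}P_v(S_r=o)=\frac d{d+1}P_o(|S_r|=|v|)\ge\frac d{d+1}\,\frac{|v|}r\,\P(X_r=|v|).
\]
Now (c) follows from the local limit theorem for the binomial distribution.
\end{proof}

\subsection{Frog model tools}
The next lemma replaces the formula for a Poisson void probability. It applies to each of the frog processes in this paper; we write $T_w$ for its visiting times.

\begin{lemma}\label{l:void}
For every initially sleeping vertex $w$ and every time $t$, let $\mathcal A_w(t)$ be a deterministic set of paths. Let $Z$ be the number of such visited vertices $w$ for which $\eta_w\ge1$ and the path of the first frog lies in $\mathcal A_w(T_w)$. Put
\[
\Sigma=p\sum_{w:\,T_w<\infty}P_w\big(\mathcal A_w(T_w)\big).
\]
Then $\P(Z\le a/2,\ \Sigma\ge a)\le e^{-a/8}$ for all $a>0$.
\end{lemma}

\begin{proof}
Reveal the paths of the initially awake frogs. Then list the visited vertices in order of their visiting times, breaking ties by a fixed rule. When $w$ is listed, reveal $\eta_w$ and the entire paths of its frogs. The next vertex and its visiting time are determined by what has been revealed, while its frogs are independent of it. Hence, if $Z_k$ and $\Sigma_k$ are the contributions of the first $k$ vertices, $\exp(-Z_k+(1-e^{-1})\Sigma_k)$ is a supermartingale. The claim follows from Fatou's lemma and $\frac12-e^{-1}>\frac18$.
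\end{proof}

Next we record a recursion that ignores time. Let $v\ne o$ and keep all sleeping frogs of $\T_v$, including those at $v$. Start $k$ independent walks at $v$, called \emph{entrants}, and stop all frogs at $\bar v$. Let $R(k)$ be the number of frogs, entrants included, that reach $\bar v$. Adding entrants one at a time makes $(R(k))_{k\ge0}$ a non-decreasing process with $R(0)=0$.

\begin{lemma}\label{l:queue}
Let $R_1,\dots,R_d$ be copies of $R$, let $\eta$ have law $\pi$, and let $I_1,I_2,\dots$ be uniform on $\{0,\dots,d\}$, all independent. Put $L_i(m)=\#\{l\le m:I_l=i\}$ and
\begin{equation}\label{eq:queue}
m_k=\inf\Big\{m:\ m=k+\eta+\sum_{i=1}^dR_i(L_i(m))\Big\},\qquad k\ge1.
\end{equation}
Then $R$ can be realized as $R(k)=L_0(m_k)$, with $L_i(m_k)$ entrants into the subtree of the $i$-th child. If instead $\eta=0$ and the $I_l$ are uniform on $\{1,\dots,d\}$, then $m_1$ has the law of $1+V_\infty$.
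\end{lemma}

\begin{proof}
The set of frogs that wake depends only on the paths and not on their timing. We may therefore keep the frogs at $v$ in a queue and release them one at a time. The $m$-th release goes to $\bar v$ if $I_m=0$. Otherwise it is the next entrant into the subtree of child $I_m$, and all frogs that reach $v$ as a result join the queue. By the strong Markov property, this gives the correct law.

After $m$ releases, the queue has length $k+\eta+\sum_iR_i(L_i(m))-m$. If it never empties, then infinitely many frogs reach $\bar v$. The same argument applies at $o$.
\end{proof}

\begin{lemma}\label{l:infinite}
If the frog model is recurrent, then $Y_v(\infty)=\infty$ almost surely for $v\ne o$.
\end{lemma}

\begin{proof}
First, $R(k)\ge k$ for all $k$ almost surely. Otherwise, considering the first violation, there is a $k$ with $\P(R(k)=k-1)>0$. At the root, the event $\{R_1(k)=k-1,\ I_1=\dots=I_k=1\}$ would then have positive probability, and it forces $V_\infty<k$.

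Let $F_h(k)$ be the number of sleeping frogs at distance less than $h$ from $v$ that are woken when there are $k$ entrants. We claim that almost surely $R(k)-k\ge F_h(k)$ for all $k$. We have just proven the case $h=0$. If $m_k=\infty$, then $R(k)=\infty$. Otherwise, writing $k_i=L_i(m_k)$, we get from \eqref{eq:queue} that
\begin{equation}\label{eq:conservation}
R(k)-k=\eta+\sum_{i=1}^d\big(R_i(k_i)-k_i\big).
\end{equation}
The claim for $h$, applied to the children, now gives the claim for $h+1$.

Thus $R(k)-k$ is at least the total number of woken frogs. By \eqref{eq:conservation} with $\eta=0$, this remains true if the frogs at $v$ are removed. Take $k=1$ and condition the entrant to be a seed. It visits infinitely many vertices, so it wakes infinitely many frogs.
\end{proof}

\section{Visiting time decay rate}\label{sec:decay}

Let $\beta=\frac12(d+1)^{-5}$. Consider independent trials with two disjoint outcomes of probability $\beta$ each, and let $G$ be the number of trials needed to see both outcomes. Then $\P(G>m)\le2e^{-\beta m}$ for integers $m\ge0$. For $v\ne o$ and $G$ independent of $Y_v$, define
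\[
\rho=5+\inf\{t:Y_v(t)\ge G\},\qquad \zeta=\min(\rho,\rho'),
\]
where $\rho'$ is an independent copy of $\rho$. These variables may be infinite. The following theorem is our finite-size criterion.

\begin{theorem}\label{thm:criterion}
For every $d\ge2$ and $p_0\in(0,1]$ there exists $\varepsilon_0>0$ with the following property. If $p\ge p_0$ and $\P(\rho>t_0)\le\varepsilon_0$ for some $t_0\ge1$, then there exist $s\in(0,1]$ and $K,c,C\in(0,\infty)$ such that for all $v$, all $w\in\T_v$ and all $t\ge0$,
\begin{align}
\P(T^v_w>t)&\le Ke^{\dist(v,w)-st},\label{eq:hitting}\\
\P(Y_v(t)<ct)&\le Ce^{-ct}.\label{eq:linear}
\end{align}
\end{theorem}

We assume $p\ge p_0$ in this section and the next. We begin with the renewal process.

\begin{lemma}\label{l:renewal}
There exist $\delta_0\in(0,1]$ and $K\ge1$, depending only on $d$ and $p_0$, such that for all $v$ and $w\in\T_v$, the time $T^v_w$ is stochastically dominated by
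\[
\Theta+\zeta_1+\dots+\zeta_{\Theta+\dist(v,w)}.
\]
Here the $\zeta_i$ are independent copies of $\zeta$, and $\Theta$ is an independent positive integer random variable with $\E[e^{2\delta_0\Theta}]\le K$.
\end{lemma}

\begin{proof}
Say that a frog at $x\notin\T_z$ \emph{seeds} $z$ if it follows the geodesic from $x$ to $z$ and then never leaves $\T_z$. If $\dist(x,z)\le5$, this has probability at least $\beta$. Conditionally on it, the path from $z$ onwards is a seed. Fix two children $y',y''$ of every vertex $y$, and call $y$ \emph{lit} once both have been seeded.

\smallskip

We first find a lit vertex. Condition on the seed at $v$, and let $(\xi_j)$ be its ray. For $j\ge1$, choose a child $a_j$ of $\xi_{2j}$ with $w\notin\T_{a_j}$. Let $E_j$ be the event that $\xi_{2j-1}$ and $\xi_{2j}$ have sleeping frogs, and that their first frogs seed $a_j'$ and $a_j''$, respectively. These events are independent and have probability at least $p_0^2\beta^2$. Let $J$ be the index of the first one that occurs. Then $a=a_J$ is lit by time $\Theta=H_{2J}+3$, and $\dist(v,a)\le\Theta$. By Lemma~\ref{l:walk}(b), for every $j$,
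\[
\P(\Theta>t+3)\le(1-p_0^2\beta^2)^j+Cd^{j}e^{-ct}.
\]
Taking $j$ to be a small multiple of $t$ gives the moment bound.

\smallskip

If $w$ is an ancestor of $a$, then $T^v_w\le\Theta$ and we are done. Otherwise $\T_a$ and $\T_w$ are disjoint. Consider the vertices $u$ of the geodesic from $a$ to $w$ that lie at least two levels below its highest vertex. List their siblings $u^*$ in order along the geodesic as $y_1,\dots,y_{k-1}$, and put $y_0=a$ and $y_k=w$. Then
\[
k\le\Theta+\dist(v,w),\qquad \dist(y_i,y_{i+1})\le4,
\]
and the subtrees $\T_{y_i}$ are pairwise disjoint. In particular, none of them contains any of $\xi_1,\dots,\xi_{2J}$, which are the only vertices whose frogs we have examined.

\smallskip

Suppose that $y_i$ is lit and that, given the information revealed so far, the two paths that seeded it are independent seeds. Run the processes in $\T_{y_i'}$ and $\T_{y_i''}$ with these seeds. They are independent of each other and of the revealed information.

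By the strong Markov property, the frogs that these processes deliver to $y_i$ continue as independent random walks. Each of them seeds $y_{i+1}'$ with probability at least $\beta$, seeds $y_{i+1}''$ with probability at least $\beta$, and cannot do both. Hence the time that either process needs to light $y_{i+1}$ on its own is dominated by $\rho$. The two times are independent, so the smaller one is dominated by $\zeta$.

We keep two frogs of the faster process that light $y_{i+1}$. Their selection depends only on the paths stopped at $y_i$ and on which frogs seed which vertex. Their remaining paths are therefore independent seeds, and we can repeat the step. All the geodesics used lie in $\T_v$, so by \eqref{eq:subadditive} the process in $\T_v$ is at least as fast as this construction. After $k$ steps, $w$ has been visited.
\end{proof}

In the other direction, progress along rays produces returning frogs.

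\begin{lemma}\label{l:arrivals}
For all $v$, all $t\ge0$ and all integers $n\ge1$,
\[
\P\Big(Y_v(t+12n)\le\frac{p_0n}{8d}\Big)\le2\max_{w\in\T_v:\,\dist(v,w)=n}\P(T^v_w>t)+e^{-p_0n/(32d)}.
\]
\end{lemma}

\begin{proof}
By Markov's inequality, the first term bounds the probability that fewer than half of the vertices $n$ levels below $v$ are visited by time $t$. Outside this event, at least half of each level $j\le n$ is visited, because the visited set is connected.

Apply Lemma~\ref{l:void}, where for $r\le t$ the set $\mathcal A_w(r)$ consists of the paths that hit $\bar v$ within $12n$ steps, and for $r>t$ it is empty. Then $Z\le Y_v(t+12n)$. Outside the above event, Lemma~\ref{l:walk}(a) gives
\[
\Sigma\ge p_0\sum_{j=1}^n\frac{d^j}2\cdot\frac{d^{-j-1}}2=\frac{p_0n}{4d}.\qedhere
\]
\end{proof}

Set $\kappa=\beta p_0/(8d)$ and $\delta=\min(\delta_0,\kappa/52)$, and define $\varepsilon_0$ by
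\begin{equation}\label{eq:epsilon}
8\,\varepsilon_0^{1/2}(7K)^{3/2}=\delta/4 .
\end{equation}
These constants depend only on $d$ and $p_0$. In Section~\ref{sec:generating}, we prove the following bound on the holding times.

\begin{proposition}\label{p:holding}
If $\P(\rho>t_0)\le\varepsilon_0$ for some $t_0\ge1$, then $\E[e^{s\zeta}]\le e^\delta$ for $s=\delta/(4t_0)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Since $s\le\delta\le\delta_0\le1$, Lemma~\ref{l:renewal} and Proposition~\ref{p:holding} give
\[
\E[e^{sT^v_w}]\le e^{\delta\dist(v,w)}\E[e^{2\delta\Theta}]\le Ke^{\dist(v,w)},
\]
which implies \eqref{eq:hitting}. Lemma~\ref{l:arrivals} with $n=\lfloor st/2\rfloor$ then gives \eqref{eq:linear}, after adjusting the constants.
\end{proof}

\section{Generating function of the holding time}\label{sec:generating}

In this section, we prove Proposition~\ref{p:holding}. As $\zeta$ is not yet known to be finite, we work with
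\[
\varphi_M=\E\big[e^{s\min(\zeta,M)}\big],\qquad M=0,1,2,\dots
\]
By monotone convergence, it suffices to show that $\varphi_M\le e^\delta$ for all $M$. We have $\varphi_0=1$ and $\varphi_{M+1}\le e^s\varphi_M\le e^{\delta/4}\varphi_M$. It is therefore enough to prove that
\begin{equation}\label{eq:bootstrap}
\varphi_M\le e^\delta\quad\Longrightarrow\quad\varphi_M\le e^{\delta/2}.
\end{equation}

Assume that $\varphi_M\le e^\delta$. If the sum in Lemma~\ref{l:renewal} exceeds $t\le M$, then it is still at least $t$ after each $\zeta_i$ is truncated at $M$. By Markov's inequality,
\begin{equation}\label{eq:truncated}
\P(T^v_w>t)\le Ke^{\delta\dist(v,w)-st},\qquad0\le t\le M.
\end{equation}

Given $t\in[0,M]$, put $n=\lfloor st/\kappa\rfloor+1$ and $t'=t-12n-5$. If $t'\ge0$, then Lemma~\ref{l:arrivals}, \eqref{eq:truncated} and the tail bound for $G$ give
\[
\P(\rho>t)=\P\big(Y_v(t'+12n)<G\big)\le2Ke^{\delta n-st'}+3e^{-\kappa n}.
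\]
The resulting bound also holds if $t'<0$, since it then exceeds $1$. By the choice of $\delta$,
\[
\delta n-st'\le13\delta n+5\delta-st\le18\delta-\tfrac34st .
\]
Since $e^{18\delta}\le2$ and $\kappa n\ge st$, we obtain
\[
\P(\rho>t)\le7Ke^{-3st/4},\qquad0\le t\le M.
\]

We have lost a quarter of the exponent, and the second subtree recovers it. For $t_0\le t\le M$,
\[
\P(\zeta>t)=\P(\rho>t)^2\le\varepsilon_0^{1/2}(7K)^{3/2}e^{-9st/8}.
\]
Hence, by \eqref{eq:epsilon},
\[
\varphi_M=1+\int_0^Mse^{st}\,\P(\zeta>t)\,dt\le e^{st_0}+8\varepsilon_0^{1/2}(7K)^{3/2}=e^{\delta/4}+\frac\delta4\le e^{\delta/2}.
\]
This proves \eqref{eq:bootstrap}.\qed

\section{Proofs of Theorems~\ref{thm:strong} and~\ref{thm:critical}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:strong}}
By Lemma~\ref{l:infinite}, $\rho<\infty$ almost surely, so Theorem~\ref{thm:criterion} applies with $p_0=p$. Take $v=o$. A union bound in \eqref{eq:hitting} gives \eqref{eq:ball}, and \eqref{eq:linear} gives \eqref{eq:visits}.

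\smallskip

It remains to prove \eqref{eq:occupied}. The initial frog is at $o$ at any given even time with positive probability, so it suffices to bound $\P(N_t\ge1)$ from below for large even $t$. Put $k=\lceil\sqrt t\rceil$ and $A=3/s$. Call a ray $o=x_0,x_1,\dots$ \emph{regular} if
\[
T_{x_{n+k}}-T_{x_n}\le Ak\qquad\text{for all }0\le n\le2t.
\]
For $n\le k$, this inequality fails with probability at most $Ke^{-k}$, by \eqref{eq:hitting}. For $n>k$, it holds by \eqref{eq:subadditive} if some $u\in\{x_{n-k+1},\dots,x_n\}$ is fertile and, with its first frog as the seed, $T^u_{x_{n+k}}\le Ak$. So a given ray fails to be regular with probability at most
\begin{equation}\label{eq:regular}
(2t+1)\big((1-p/2)^k+kKe^{-k}\big)=o(1).
\end{equation}

Fix a regular ray. The function $f(n)=n-\nu(t-T_{x_n})$ is increasing, with $f(0)<0<f(t)$. Let $m$ be the last index with $f(m)\le0$. For $m<n\le m+k$, put $r_n=t-T_{x_n}$. By regularity,
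\[
0<n-\nu r_n\le(1+A)k\qquad\text{and}\qquad t-r_n\le A(n+k).
\]
Together these give $ct\le r_n\le t$ for large $t$. Also, $r_n-n$ is even, since $T_{x_n}$ has the parity of $n$. Lemma~\ref{l:walk}(c) applies to each of these $k$ indices, so
\begin{equation}\label{eq:raysum}
\sum_{n\ge1:\,T_{x_n}\le t}d^nP_{x_n}\big(S_{t-T_{x_n}}=o\big)\ge c .
\end{equation}

Now apply Lemma~\ref{l:void} with $\mathcal A_w(r)=\{S_{t-r}=o\}$ for $r\le t$, and $\mathcal A_w(r)=\emptyset$ otherwise. Then $Z\le N_t$, and $\Sigma/p$ is the average of the left side of \eqref{eq:raysum} over a uniformly chosen ray. By \eqref{eq:regular} and Markov's inequality, with probability $1-o(1)$ the regular rays have measure at least $\frac12$. In that case $\Sigma\ge a$ for a constant $a>0$. Hence
\[
\P(N_t=0)\le e^{-a/8}+o(1).\eqno\qed
\]

\subsection{Proof of Theorem~\ref{thm:critical}}
Let $\pi$ be recurrent and put $p_0=p/2$. By Lemma~\ref{l:infinite}, there is a $t_0\ge1$ with $\P(\rho>t_0)\le\varepsilon_0/2$. This event involves the frog counts at only finitely many vertices, so its probability is continuous in $\pi$ with respect to total variation. Every law close enough to $\pi$ thus satisfies the assumptions of Theorem~\ref{thm:criterion}, and is recurrent by \eqref{eq:linear}.

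In particular, recurrence at $\mu_c(d)$ would imply recurrence at some smaller density, which is impossible.\qed

\section{Proof of Theorem~\ref{thm:asymptotic}}\label{sec:asymptotic}

\subsection{Transience}
Let $\pi$ have mean $\mu\le d/e-5/4$, so that $d\ge4$. Put $b=(d+1)/e$ and $\theta=1/(d-b)\in(1/d,1)$. Since $(e-1)(b-1)<d-b$,
\begin{equation}\label{eq:mean}
(1-\theta)(b-1)\ge b-1-\frac1{e-1}\ge\frac de-\frac54\ge\mu .
\end{equation}

Let $R^h$ be the process $R$ with sleeping frogs only at distance less than $h$ from $v$. Lemma~\ref{l:queue} constructs $R^{h+1}$ from copies of $R^h$. We claim that
\begin{equation}\label{eq:stopping}
\E[R^h(\tau)]\le\theta\,\E[\tau]+(1-\theta)\P(\tau\ge1)
\end{equation}
for every stopping time $\tau$ of $R^h$, which may also depend on independent randomness. By monotone convergence, we may assume that $\tau$ is bounded. The event $\{\tau=0\}$ is independent of $R^h$, so we may also assume $\tau\ge1$.

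For $h=0$, Wald's identity gives $\E[R^0(\tau)]=\E[\tau]/d$, and \eqref{eq:stopping} holds. Assume it for $h$, and let $\tau$ be a stopping time of $R^{h+1}$. Then $m_\tau$ is a stopping time for the successive releases from the queue. It is integrable, because the number of frogs is integrable and the walks are transient. By Wald's identity,
\[
\ell:=\E[R^{h+1}(\tau)]=\frac{\E[m_\tau]}{d+1}=\E[L_i(m_\tau)],\qquad 0\le i\le d.
\]

Let $U_m$ be the number of children entered in the first $m$ releases, and let $\psi(x)=-\log(1-\frac x{d+1})$. If $U_m=j<d$, the expected increment of $\psi(U_m)$ is
\[
\frac{d-j}{d+1}\log\Big(1+\frac1{d-j}\Big)\le\frac1{d+1}.
\]
Optional stopping and Jensen's inequality give $\psi(\E[U_{m_\tau}])\le\ell$. Using the tangent to $1-e^{-\ell}$ at $\ell=1$, we get
\[
\E[U_{m_\tau}]\le(d+1)(1-e^{-\ell})\le d+1-b+b(\ell-1).
\]

For $i\ge1$, the event $\{L_i(m_\tau)\le l\}$ is determined by $R_i(1),\dots,R_i(l)$ and by variables independent of $R_i$. So \eqref{eq:stopping} applies to each child. Taking expectations in \eqref{eq:queue},
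\[
(d+1)\ell\le\E[\tau]+\mu+d\theta\ell+(1-\theta)\big(d+1-b+b(\ell-1)\big).
\]
By the choice of $\theta$, this rearranges to
\[
\frac{\ell-1}\theta\le\E[\tau]-1+\mu-(1-\theta)(b-1).
\]
Together with \eqref{eq:mean}, it proves \eqref{eq:stopping} for $h+1$.

At the root, Lemma~\ref{l:queue} and \eqref{eq:stopping} give $\E[m_1]\le1+\theta\,\E[m_1]+(1-\theta)d$ in every truncated model, where $\E[m_1]$ is finite. Letting $h\to\infty$, we obtain $\E[V_\infty]\le d+\theta/(1-\theta)$.

\subsection{Recurrence}\label{sec:upper}
Fix $\alpha>\alpha'>1/e$ and let $\pi=\Poi(\alpha(d+1))$. We show that the model is recurrent for large $d$.

Embed $\T$ in the $(d+1)$-regular tree. A random walk there visits every vertex of the ray from its starting point to its limit, and this ray is a uniform non-backtracking path. Erasing the parts of the walk outside $\T$ leaves a random walk on $\T$, possibly cut off at a visit to $o$. We may therefore let each sleeping frog follow only an independent non-backtracking path.

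In this model, send one frog down a uniform ray from $v\ne o$, and let $Y$ be the number of frogs of $\T_v$ that reach $\bar v$. The initial frog at $o$ visits a uniform ray, so it suffices to show that $Y=\infty$ almost surely.

Suppose that $Y$ stochastically dominates $\Poi(\lambda)$ for some $\lambda\ge0$. The incoming frog enters one child of $v$, and $v$ itself sends $\Poi(\alpha)$ frogs to each neighbor. For each child, we use only the first frog that enters it. Its subtree then returns an independent copy of $Y$, from which we keep $\Poi(\lambda)$ frogs. These split into independent $\Poi(\lambda/d)$ groups, one for each of the other $d$ neighbors of $v$.

Let $W$ be the number of children that are never entered in this way. It is independent of the groups directed to $\bar v$. So $Y$ dominates a Poisson variable with random mean $\Lambda=\alpha+\lambda(1-W/d)$. We will find $\varepsilon>0$ such that for all large $d$ and all $\lambda\ge0$,
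\begin{equation}\label{eq:gain}
\E[e^{\lambda W/d-\alpha}]\le e^{-\varepsilon}.
\end{equation}

This suffices. The function $y\mapsto\P(\Poi(-\log y)\le n)$ has derivative $(-\log y)^n/n!$, so it is increasing and concave on $(0,1]$. By \eqref{eq:gain}, $\E[e^{-\Lambda}]\le e^{-\lambda-\varepsilon}$. Jensen's inequality then shows that $Y$ dominates $\Poi(\lambda+\varepsilon)$, cf.\ \cite{MSH03}. Iterating from $\lambda=0$ gives $Y=\infty$.

\smallskip

The values of $W$ with $\lambda W/d\le\alpha'$ contribute at most $e^{\alpha'-\alpha}<1$ to \eqref{eq:gain}. We show that the other values contribute $o(1)$, uniformly in $\lambda$.

Put $x_k=\alpha+\lambda(1-k/d)$. Suppose that a given set of $k$ children is the set of those never entered. Then none of them receives a frog from $v$ or from the remaining children, while every remaining child except the first does. Hence
\begin{equation}\label{eq:binomial}
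\P(W=k)\le\binom{d-1}ke^{-kx_k}(1-e^{-x_k})^{d-1-k}.
\end{equation}
Let $f=k/d$ satisfy $\lambda f>\alpha'$. Then $x_k\ge\alpha'/f$, and $r:=fe^{\alpha'/f}\ge e\alpha'>1$. By \eqref{eq:binomial} and Chernoff's bound,
\[
\P(W=k)\le\P\big(\Bin(d,e^{-\alpha'/f})\ge k\big)\le e^{-dg(f)},\qquad g(f)=f\Big(\log r-1+\frac1r\Big).
\]
The function $g$ is positive and continuous on $(0,1]$ and tends to $\alpha'$ at $0$, so $\gamma=\inf g>0$. For $\lambda\le\gamma d/2$, these values of $k$ thus contribute at most $de^{-\gamma d/2}$.

For $\lambda>\gamma d/2$, we use \eqref{eq:binomial} in the form
\[
\P(W=k)e^{\lambda k/d}\le\binom{d-1}ke^{-\alpha k}e^{-\lambda k(d-1-k)/d}.
\]
For $k=d-1$, the right side is $e^{-\alpha(d-1)}$. For $1\le k\le d-2$, it is at most $(de^{-\gamma d/8})^{j}$ with $j=\min(k,d-1-k)\ge1$. The sum over $k\ge1$ tends to $0$, which proves \eqref{eq:gain}.\qed

\section{Cover time}\label{sec:cover}

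In this section, we prove Theorem~\ref{thm:cover}. We assume recurrence, so \eqref{eq:hitting} and \eqref{eq:linear} hold. Constants depend on $d$ and $\pi$, but not on $n$.

We work on $B(n)$ and call $n-|v|$ the \emph{height} of $v$. Each walk is coupled with a walk on $\T$ until it first hits a leaf. Seeds and fertile vertices are defined through these walks on $\T$. If $v$ has height $h$, then the process in $\T_v$ is the same on both trees up to time $h$.

\subsection{Returns from a finite subtree}

\begin{lemma}\label{l:fill}
There exist $h_0,c,C$ with the following property. Wake the frogs at a vertex $u\ne o$ of height $h\ge h_0$, and stop all frogs at $\bar u$. With probability at least $c$, at least half of the vertices of $\T_u$ of height $h_0$ are visited by time $Ch$.
\end{lemma}

\begin{proof}
Condition on $u$ being fertile. Fix a path $u=u_h,u_{h-1},\dots,u_0$ to a leaf, and put $\varepsilon=s/2$. Call $j\le h$ \emph{bad} if one of the following holds:
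\begin{itemize}
\item no $u_i$ with $(1-\varepsilon)j\le i\le(1-\varepsilon/2)j$ is fertile;
\item $u_j$ is fertile, but the process seeded by its first frog does not reach $u_{\lceil(1-\varepsilon)j\rceil}$ by time $j$.
\end{itemize}
By \eqref{eq:hitting}, $j$ is bad with probability at most $(1-p/2)^{\varepsilon j/2-1}+Ke^{-sj/2}$. Choose $h_0$ so that these bounds sum to at most $\frac14$ over $j\ge h_0$.

If no $j\ge h_0$ is bad, we pass from one fertile vertex to the next, and each step multiplies the height by at most $1-\varepsilon/2$. By \eqref{eq:subadditive}, $u_{h_0}$ is then visited by time $2h/\varepsilon$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{l:late}
There exist $c_1,C_1,c>0$ with the following property. Let $y\ne o$ have height $h$, let $j<h-h_0$, and let $A$ be a set containing at least half of the vertices $j$ levels below $y$. Wake the frogs on $A$ at time $0$ and stop all frogs at $\bar y$. For $C_1h\le t\le d^h$, the probability that fewer than $c_1t$ frogs reach $\bar y$ by time $t$ is at most $e^{-cd^j}+e^{-ct}$.
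\end{lemma}

\begin{proof}
The events of Lemma~\ref{l:fill} are independent for different vertices on the same level. So, except with probability $e^{-cd^j}$, at least $cd^h$ vertices of height $h_0$ are visited by time $Ch\le t/2$. By Lemma~\ref{l:void}, it suffices to show that a walk from such a vertex hits $\bar y$ within $t/2$ steps with probability at least $ctd^{-h}$.

This probability only decreases if the walk starts at a leaf. Decompose the walk into excursions from the set of leaves, stopped at $\bar y$. Each has bounded mean duration and reaches $\bar y$ with probability $q=(d-1)/(d^{h+1}-1)\in[\frac12d^{-h},d^{-h}]$. Conditionally on doing so, its mean duration is at most $Ch$, by reversal of the drift as in Lemma~\ref{l:walk}(a).

For $k\le ct$ with $c$ small, the first $k$ excursions all fail and take total time at most $t/4$ with probability at least $\frac12$. If $C_1$ is large, the next one succeeds within time $t/4$ with probability at least $q/2$. These events are disjoint for different $k$, and summing over $k$ gives the claim.
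\end{proof}

\subsection{Renewal along a path to a leaf}
Let $t_*=d^{h_*}$, where $h_*\ge1$ will be chosen later, and let $\sigma>0$. A \emph{stream at $x$ with delay $D$} is a family of frogs that start independent random walks from $x$ at given times, such that at least $\lfloor\sigma t\rfloor$ of them start by time $D+t$, for every $t\in[0,t_*]$.

\begin{lemma}\label{l:stream}
There exist $\sigma,c,C>0$, not depending on $h_*$, with the following property. Let $y$ be a grandchild of $x$ of height $h\ge h_*$. Let a stream at $x$ with delay $D$ wake the sleeping frogs of $\T_y$, assumed independent of it, and stop those frogs at $\bar y$. There is a random variable $\Delta$, determined by this process, with $\P(\Delta>t)\le Ce^{-ct}$ for all $t$, such that if $\Delta\le t_*$, the frogs arriving from $\T_y$ form a stream at $\bar y$ with delay $D+\Delta$.
\end{lemma}

\begin{proof}
Take $D=0$. Say that an integer $t\in[1,t_*]$ \emph{fails} if fewer than $\sigma t$ frogs of $\T_y$ have reached $\bar y$ by time $t$. It suffices to show that $t$ fails with probability at most $Ce^{-ct}$. Indeed, we then let $\Delta-1$ be the largest failing time, or $0$ if there is none. The arriving frogs continue independently by the strong Markov property.

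Put $C_2=\max(56,2C_1)$ and let $c_0$ be the constant $c$ in \eqref{eq:linear}. Choose $\sigma=\min(c_0/C_2,c_1/2)$. By adjusting $C$, we may assume that $t$ is large.

Suppose first that $t\le C_2h$. Except with probability $Ce^{-ct}$, some frog of the stream seeds $y$ by time $t/2$. Apply \eqref{eq:linear} to the resulting process at time $t/C_2\le\min(h,t/2)$.

Suppose now that $t>C_2h$. With probability at least $c_2=\frac14(d+1)^{-2}$, a frog of the stream steps directly to $y$ and then reaches a leaf within $12h$ steps without leaving $\T_y$. This takes time at most $t/4$, and the leaf is uniform. Let $j$ be maximal with $d^j\le c_3t$, where $c_3=\min(d^{-h_0-1},c_2\sigma/16)$. Then $j<h-h_0$. By a union bound over subsets, the probability that the stream visits fewer than half of the vertices $j$ levels below $y$ by time $t/2$ is at most
\[
2^{d^j}(1-c_2/2)^{\lfloor\sigma t/4\rfloor}\le Ce^{-ct}.
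\]
Outside this event, condition on the stream and apply Lemma~\ref{l:late} with time $t/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}
Let $h_*$ be minimal with $t_*\ge C_3n\log n$, where $C_3$ is a large constant. By \eqref{eq:ball}, there is a $c\in(0,\frac12)$ such that, with probability tending to $1$, all vertices at depth $\lfloor cn\rfloor$ are visited by time $n$. At the cost of adding $n$ to the cover time, we may therefore wake the frogs on this level at time $0$.

Fix a path $o=x_0,\dots,x_n$ to a leaf and put $y_i=x_{i+1}^*$. Apply Lemma~\ref{l:late} to $y_0$ for all integers $t\in[Cn,t_*]$. If $C$ is large, then except with probability $d^{-2n}$, the frogs of $\T_{y_0}$ form a stream at $x_0$ with delay $\lceil Cn\rceil$.

Now apply Lemma~\ref{l:stream} successively to the disjoint subtrees $\T_{y_1},\dots,\T_{y_i}$, where $i=n-h_*-1$. Each increment of the delay has a uniform exponential tail conditionally on the past. So, except with probability $d^{-2n}$, their sum is at most $Cn\le t_*$. We obtain a stream at $x_i$ in which $\lfloor\sigma t_*\rfloor$ frogs start by time $Cn+t_*$.

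It remains to hit $x_n$. Put $m=h_*+2$, and stop a walk from $x_i$ when it reaches $\{x_{i-1},x_n\}$. If the vertex of the path nearest to $z$ is $x_{i-1+k}$, with $1\le k<m$, then a walk from $z$ is stopped at $x_n$ with probability $k/m$. There are at most $2d^{m-k}$ such vertices $z$. The walk from $x_i$ visits each of them at most $d+1$ times in expectation, since the effective resistance between $x_i$ and the stopping set is at most $1$. The stopping time $H$ therefore satisfies
\[
P_{x_i}(S_H=x_n)=\frac1m,\qquad E_{x_i}[H;\,S_H=x_n]\le\sum_{k\ge1}2(d+1)d^{m-k}\frac km\le\frac{4(d+1)d^m}m.
\]
By Markov's inequality, each frog of the stream hits $x_n$ within $8(d+1)d^2t_*$ steps with probability at least $1/(2m)$. For large $n$ we have $m\le3\log n$. So, if $C_3$ is large, all $\lfloor\sigma t_*\rfloor$ frogs fail with probability at most $d^{-2n}$. A union bound over the $d^n$ leaves completes the proof.\qed

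\end{document}
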